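\documentclass[12pt]{article}
\usepackage{a4,amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand\NN{{\mathbb N}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\EE{{\mathbb E}}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cR{\mathcal R}
\newcommand\ep{\varepsilon}
\newcommand\pu{\pi_{\mathrm u}}

\title{Palettes and the values of uniform Tur\'an density in all uniformities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The uniform Tur\'an density of an $r$-graph $F$ is the largest edge density that large $F$-free $r$-graphs can maintain on all their linear-sized vertex sets. Lamaison showed that $1/4$ and $\binom r2^{-\binom r2}$ occur as such densities for every $r\ge3$, and proposed that, as for $r=3$, the density is always determined by palette constructions.

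We prove this palette characterization for every $r$, every forbidden family and every level of the Reiher--R\"odl--Schacht hierarchy. We use it to show that every algebraic number in $[0,1)$ is the uniform Tur\'an density of a single $r$-graph for all large $r$, and that the same is true of some transcendental number. We also show that a value attained in one uniformity is attained in all larger ones, and that algebraic numbers of arbitrarily large degree are attained for each $r\ge3$.
\end{abstract}

\section{Introduction}

Tur\'an-type problems ask how many edges an $r$-uniform hypergraph (an $r$-graph) can have if it avoids a given subgraph. The best known constructions tend to have large independent sets, and Erd\H os and S\'os~\cite{ES} proposed a variant in which every large vertex set must be dense. Reiher, R\"odl and Schacht~\cite{RRSm,RRSz} placed this variant in a hierarchy. For a $j$-graph $G$, let $K_r(G)$ be the family of $r$-sets all of whose $j$-subsets are edges of $G$.

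\begin{definition}
Let $1\le j\le r-2$. An $r$-graph $H$ on $n$ vertices is \emph{$(d,\eta,j)$-dense} if $|E(H)\cap K_r(G)|\ge d|K_r(G)|-\eta n^r$ for every $j$-graph $G$ on $V(H)$. For a family $\cF$ of $r$-graphs, $\pi_j(\cF)$ is the supremum of those $d\in[0,1]$ such that for every $\eta>0$ there are arbitrarily large $\cF$-free $(d,\eta,j)$-dense $r$-graphs. The \emph{uniform Tur\'an density} is $\pu=\pi_1$.
\end{definition}

Forbidden hypergraphs are always assumed to have an edge. We are interested in the sets
\[\Pi_r=\{\pu(F): F\text{ is an $r$-graph}\}\subseteq[0,1).\]

Several elements of $\Pi_3$ are known. They include $1/4$~\cite{GKV}, $4/27$~\cite{BCKMM}, the least positive element $1/27$~\cite{RRSz,GKL}, and $1/2$, which is the density of the tetrahedron~\cite{Buc,KKLLSW}. Much of the recent progress relies on a theorem of Lamaison~\cite{LamP}, which expresses the uniform Tur\'an density of a $3$-graph in terms of finite objects called palettes. Lin, Sun, Wang and Zhou~\cite{LSWZ} extended that theorem to $\pi_{r-2}$ for all $r$.

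For $r\ge4$, Lamaison~\cite{Lam} proved that $\Pi_r$ contains $1/4$ and $\binom r2^{-\binom r2}$. Li and Liu~\cite{LLz} then characterized the $r$-graphs with $\pi_j(F)=0$, which shows that the second number is the least positive element of $\Pi_r$. We know of no other positive number that has been shown to lie in $\Pi_r$ for $r\ge5$.

More is known if one may forbid a family. King, Piga, Sales and Sch\"ulke~\cite{KPSS} obtained irrational densities from finite families of $3$-graphs. Infinite families attain whole intervals, for $r=3$~\cite{LLP} and at level $r-2$ for large $r$~\cite{LLs}; a similar result for the other levels is announced in~\cite{LLz}. For single hypergraphs, algebraic values of large degree have been found for the ordinary and minimum degree Tur\'an densities~\cite{ADLY,XY}, but we are not aware of an irrational element of any $\Pi_r$ in the literature.

Our first result replaces the two values from~\cite{Lam} by all algebraic numbers, and shows that even these do not exhaust the possibilities.

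\begin{theorem}\label{thm:values}
Every algebraic number $\alpha\in[0,1)$ belongs to $\Pi_r$ for all sufficiently large $r$. There is also a transcendental number that belongs to $\Pi_r$ for all sufficiently large $r$.
\end{theorem}

The bound on $r$ has to depend on $\alpha$, because each $\Pi_r$ has a gap above $0$. The next two results apply to every uniformity.

\begin{theorem}\label{thm:mono}
We have $\Pi_3\subseteq\Pi_4\subseteq\Pi_5\subseteq\cdots$. Moreover, if $\cF$ is a non-empty finite family of $r$-graphs, each with at most $r'$ vertices, then $\pu(\cF)\in\Pi_{r'}$.
\end{theorem}

\begin{theorem}\label{thm:degree}
For every $r\ge3$ and $k\ge1$, the set $\Pi_r$ contains an algebraic number of degree $2^k$. For $k=1$ one can take $2\sqrt3/9$.
\end{theorem}

All three theorems rest on a palette characterization valid in every uniformity. If $J=\{v_1<\dots<v_t\}$ is an ordered set and $I\subseteq[t]$, we write $J_I=\{v_i:i\in I\}$.

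\begin{definition}
Let $\cR=\{I\subseteq[r]:j<|I|<r\}$; its elements are called \emph{roles}. An \emph{$(r,j)$-palette} $P$ consists of a non-empty finite set $C$ of colors and a set $A\subseteq C^{\cR}$ of \emph{admissible patterns}. Its density is $d(P)=|A|/|C|^{|\cR|}$. It \emph{colors} an $r$-graph with ordered vertex set if there is a map $\varphi$ from the sets of vertices to $C$ such that $(\varphi(e_I))_{I\in\cR}\in A$ for every edge $e$. It colors an unordered $r$-graph if it colors some ordering of it.
\end{definition}

\begin{theorem}\label{thm:palette}
For all $1\le j\le r-2$ and every family $\cF$ of $r$-graphs,
\[\pi_j(\cF)=\sup\{d(P):P\text{ is an $(r,j)$-palette that colors no member of }\cF\}.\]
Moreover, for every $s$ there is such a palette with $s$ colors and density at least $\pi_j(\cF)-4^r/s$.
\end{theorem}

The case $j=1$ is the statement proposed at the end of~\cite{Lam}. That paper also explains why the proof for $3$-graphs does not extend: the information held by a pair of vertices can concern several other vertices at once. We avoid this obstacle by passing to a random hypergraph on $\NN$ and proving a representation theorem for it. The random hypergraphs in question are the ones used by Li and Liu~\cite{LLz}, and our representation theorem is an ordered counterpart of a theorem of Coregliano and Towsner~\cite{CT} on exchangeable structures.

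Section~\ref{sec:prelim} collects some preliminary results. Section~\ref{sec:ordered} reduces Theorems~\ref{thm:values}--\ref{thm:degree} to existence statements and density statements. The existence statements are derived from Theorem~\ref{thm:palette} in Section~\ref{sec:exist}. Section~\ref{sec:arrays} contains the representation theorem, which is used in Section~\ref{sec:palette} to prove Theorem~\ref{thm:palette}. The density statements are proved in Section~\ref{sec:density}, and Section~\ref{sec:concl} has some concluding remarks.

\section{Preliminaries}\label{sec:prelim}

As in~\cite{Lam}, we need the following consequence of a theorem of Fishburn and Graham.

\begin{lemma}[\cite{FG}]\label{lem:FG}
For all $t,d$ there is $N$ with the following property. For every linear order $\prec$ on $[N]^d$ there are $t$-sets $S_1,\dots,S_d\subseteq[N]$ and $i\in[d]$ such that, on $S_1\times\dots\times S_d$, either $x_i<y_i$ always implies $x\prec y$, or it always implies $x\succ y$.
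\end{lemma}

We also use P\'olya's theorem~\cite[\S2.24]{HLP} in the following form: if a real polynomial is positive on $[0,1]$, then for all large $k$ its coefficients in the basis $z^s(1-z)^{k-s}$, $0\le s\le k$, are positive.

For $R\subseteq\{0,1\}^k$, let $p_R(z)$ be the probability that $R$ contains a random vector whose entries are independently equal to $1$ with probability $z$. Call $R$ \emph{rigid} if it contains neither constant vector, and some vector in $R$ has its complement outside $R$.

\begin{lemma}\label{lem:poly}
For every algebraic $\alpha\in(0,1)$ there are $k\ge3$ and a rigid $R\subseteq\{0,1\}^k$ with $\max_{[0,1]}p_R=\alpha$.
\end{lemma}

\begin{proof}
We first construct $P\in\ZZ[w]$ such that $P(0)=0$, $P(w)/w$ is positive on $[0,1/4]$, and $\max_{[0,1/4]}P=\alpha$.

Let $K=\QQ(\alpha)$. Choose an algebraic integer $\beta>0$ generating $K$ whose other real conjugates are all negative. This is possible because $K$ is dense in $K\otimes\mathbb R$, the non-generators lie in finitely many proper subspaces, and we may multiply by a positive integer. Let $\mu$ be the minimal polynomial of $\beta$. Since $\mu'(\beta)\ne0$, there is $T\in\QQ[y]$ with $T(\beta)=\alpha$ and $T'(\beta)=0$. Take $N\in\NN$ with $NT\in\ZZ[y]$ and $N\beta>4$, and put
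\[m(w)=(Nw)^{\deg\mu}\,\mu\big(1/(Nw)\big)\in\ZZ[w].\]
The only root of $m$ in $[0,1/4]$ is the simple root $w_0=1/(N\beta)$. As $\mu$ is monic, $1-m^2=NwG$ for some $G\in\ZZ[w]$. Hence $P_0=(1-m^2)\,T(G)$ lies in $\ZZ[w]$ and vanishes at $0$. Since $G(w_0)=\beta$, we have $P_0(w)=\alpha+O((w-w_0)^2)$.

We take $P=P_0+wm^2U$, where $U\in\ZZ[w]$ is to satisfy
\begin{equation}\label{eq:U}
\frac{P_0}{w}+m^2U>0\qquad\text{and}\qquad\frac{\alpha-P_0}{m^2}-wU>0\qquad\text{on }[0,1/4].
\end{equation}
Both fractions extend continuously to $[0,1/4]$, and \eqref{eq:U} gives the required properties of $P$.

For each fixed $w$, the values of $U(w)$ satisfying \eqref{eq:U} form a non-empty open interval. Indeed, for $w\notin\{0,w_0\}$ the condition says that $0<P(w)<\alpha$; at $0$ all large values work; and at $w_0$ all sufficiently negative values work. A value that works at a point also works nearby, so a partition of unity gives a continuous solution $U$ with $U(0)\in\ZZ$. Extend it continuously to $[0,1]$ with $U(1)=0$. The integer polynomials $\sum_s\lfloor U(s/n)\binom ns\rfloor w^s(1-w)^{n-s}$ are within $1/n$ of the Bernstein polynomials of $U$, so they converge uniformly to $U$. One of them therefore satisfies \eqref{eq:U}.

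Now let $p(z)=P(z(1-z))$. Applying P\'olya's theorem to $p(z)/(z(1-z))$ and to $1-p(z)$, for large $k$ we can write $p(z)=\sum_sa_sz^s(1-z)^{k-s}$ with $0\le a_s\le\binom ks$. The $a_s$ are integers, $a_0=a_k=0$, and $a_1=a_{k-1}=P'(0)>0$. Take $k>P'(0)+1$, and let $R$ have exactly $a_s$ vectors with $s$ ones. Since $a_1>0$ and $a_{k-1}<k$, we can arrange that $R$ contains a vector with a single one but not its complement.
\end{proof}

\section{Ordered hypergraphs and relations}\label{sec:ordered}

From here on an \emph{$r$-palette} is an $(r,1)$-palette. For a family $\cG$ of ordered $r$-graphs, let $p(\cG)$ be the supremum of the densities of the $r$-palettes that color no member of $\cG$. Our first existence statement realizes such numbers by single unordered hypergraphs.

\begin{theorem}\label{thm:single}
Let $r'\ge r\ge3$, and let $\cG$ be a non-empty finite family of ordered $r$-graphs. Suppose that either all members of $\cG$ are orderings of the same $r$-graph, or all of them have at most $r'$ vertices. Then $p(\cG)\in\Pi_{r'}$.
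\end{theorem}

A \emph{$k$-ary relation} on a finite set $C$ is a set $Q\subseteq C^k$, and its density is $|Q|/|C|^k$. We write $D\to Q$ if there is a \emph{homomorphism} from $D$ to $Q$, that is, a map of ground sets sending tuples of $D$ to tuples of $Q$. An \emph{instance} is a non-empty relation in which no tuple has a repeated entry. It is \emph{acyclic} if its ground set can be ordered so that all tuples are increasing. For a family $\cD$ of $k$-ary instances, let $\lambda(\cD)$ be the supremum of the densities of the relations $Q$ such that $D\not\to Q$ for all $D\in\cD$.

\begin{theorem}\label{thm:relation}
If $k\ge2$ and $\cD$ is a non-empty finite family of acyclic $k$-ary instances, then $\lambda(\cD)\in\Pi_r$ for all large $r$.
\end{theorem}

The density statements are as follows.

\begin{theorem}\label{thm:trees}
Let $\lambda_1=0$ and $\lambda_k=2/\sqrt{27(1-\lambda_{k-1})}$ for $k\ge2$. Then $\lambda_k$ has degree $2^{k-1}$, and there is an ordered $3$-graph $T_k$ with $p(\{T_k\})=\lambda_k$.
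\end{theorem}

\begin{theorem}\label{thm:rigid}
If $R\subseteq\{0,1\}^k$ is rigid, then $\max_{[0,1]}p_R=\lambda(\cD)$ for some finite family $\cD$ of acyclic $k$-ary instances.
\end{theorem}

\begin{theorem}\label{thm:trans}
There is a finite family $\cD$ of acyclic instances for which $\lambda(\cD)$ is transcendental.
\end{theorem}

By Theorem~\ref{thm:palette}, $\pu(\cF)=p(\cG)$, where $\cG$ consists of all orderings of the members of $\cF$. So Theorem~\ref{thm:mono} follows from Theorem~\ref{thm:single}. Theorem~\ref{thm:degree} follows from Theorems~\ref{thm:single} and~\ref{thm:trees}. Theorem~\ref{thm:values} follows from Lemma~\ref{lem:poly} and Theorems~\ref{thm:relation}, \ref{thm:rigid} and~\ref{thm:trans}, together with the fact that a single edge has density $0$.

\section{Proof of the existence theorems}\label{sec:exist}

The next lemma lets us choose which vertex orders matter. The construction, which places copies of a hypergraph in a grid with one coordinate for each order, is taken from~\cite{Lam}; see also the palette classification of Kr\'al', Ku\v cer\'ak, Lamaison and Tardos~\cite{KKLT}.

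\begin{lemma}\label{lem:orders}
Let $D$ be an $r$-graph with linear orders $<_1,\dots,<_d$ on its vertex set. There is an $r$-graph $F$ such that, for every $r$-palette $P$:
\begin{enumerate}
\item if $P$ colors some $(D,<_i)$, then $P$ colors $F$;
\item if $P$ colors $F$, then $P$ colors some $(D,<_i)$ or its reverse.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t=|V(D)|$, let $N$ be given by Lemma~\ref{lem:FG}, let $m$ be large, and put $n=m^d$. Call a map $V(D)\to[m]^d$ \emph{aligned} if, for each $i$, its $i$-th coordinate is strictly increasing with respect to $<_i$. Aligned maps correspond to $d$-tuples of $t$-subsets of $[m]$. An aligned map is \emph{good} for a linear order $\prec$ on $[m]^d$ if it pulls $\prec$ back to some $<_i$ or its reverse. Every product of $N$-subsets of $[m]$ contains the image of a good map. By averaging, at least a proportion $c=\binom Nt^{-d}$ of the aligned maps are good for $\prec$.

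Choose $L=\lceil n^{4/3}\rceil$ aligned maps independently and uniformly at random. By Chernoff's bound, the probability that fewer than $cL/2$ of them are good for a given order is at most $e^{-cL/8}=o(1/n!)$. Two of the images share two points with probability $O(n^{-2})$, so the expected number of such pairs is $O(n^{2/3})$. Thus, for some outcome, we can delete at most $n$ maps so that any two remaining images share at most one point, and every order still has a good map. Let $F$ be the union of the remaining copies of $D$.

If $P$ colors $(D,<_i)$, sort $[m]^d$ by the $i$-th coordinate, breaking ties arbitrarily. Every copy of $D$ is then ordered by $<_i$. The copies can be colored separately, as no set of size at least two lies in two of them. If $P$ colors $(F,\prec)$, then it colors a copy of $D$ that is good for $\prec$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
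For $G\in\cG$, let $G^+$ be the $r'$-graph obtained by adding $r'-r$ new vertices to each edge, with different new vertices for different edges. Let $G^\to$ be an ordering of $G^+$ that extends the order of $G$ and puts the new vertices last. Let $G^\gets$ be the reverse of $G^\to$.

Let $Q$ be an $r'$-palette with $d(Q)>p(\cG)$. Restricting its admissible patterns to the roles $I\subsetneq[r]$ gives an $r$-palette of density at least $d(Q)$, which colors some $G\in\cG$. Then $Q$ colors $G^\to$, because each set that remains to be colored lies in only one edge. The same argument, applied to the mirror image of $Q$, shows that $Q$ colors $H^\gets$ for some $H\in\cG$.

Conversely, let $P$ be an $r$-palette that colors no member of $\cG$. Let $P^+$ be the $r'$-palette admitting every pattern whose restriction to the roles $I\subsetneq[r]$ is admissible in $P$. Then $d(P^+)=d(P)$, and $P^+$ colors no $G^\to$.

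We now define an $r'$-graph $D$ with one order $<_{G,H}$ for each pair $G,H\in\cG$. In the first case of the theorem, $D$ consists of two disjoint copies of the common $r'$-graph $G^+$, and $<_{G,H}$ orders them as $G^\to$ and $H^\gets$.

In the second case, each $G^+$ has a \emph{neutral} order, defined as follows. Give the vertices of $G$ distinct labels from $[r']$, give the new vertices of each edge the labels missing from that edge, and sort by label. Every vertex then has the same position in all its edges, so any palette with an admissible pattern colors this ordering. Let $D$ be the disjoint union of two copies of $G^+$ for each $G\in\cG$. In $<_{G,H}$, the first copy of $G^+$ is ordered as $G^\to$, the second copy of $H^+$ is ordered as $H^\gets$, and all other copies are ordered neutrally.

In both cases, every $Q$ with $d(Q)>p(\cG)$ colors some $(D,<_{G,H})$. On the other hand, $P^+$ colors neither $(D,<_{G,H})$, which contains $G^\to$, nor its reverse, which contains $H^\to$. By Theorem~\ref{thm:palette}, the $r'$-graph $F$ given by Lemma~\ref{lem:orders} has $\pu(F)=p(\cG)$.
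\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relation}]
Order each $D\in\cD$ so that its tuples are increasing. Replace each element $v$ by two consecutive vertices $(v,1),(v,2)$, and each tuple by the set of its $2k$ vertices. This gives an ordered $2k$-graph $G_D$. By Theorem~\ref{thm:single} it suffices to prove that $p(\{G_D:D\in\cD\})=\lambda(\cD)$.

Given a relation $Q$, consider the palette admitting all patterns whose entries in the roles $\{1,2\},\dots,\{2k-1,2k\}$ form a tuple of $Q$. It has the same density as $Q$, and it colors $G_D$ only if $D\to Q$. This proves one inequality.

Given a $2k$-palette $P$ and a large $n$, assign an independent uniform color to each sequence of at most $2k$ elements of $[n]\times\{1,2\}$. Put $(i_1,\dots,i_k)$ in $Q\subseteq[n]^k$ if the colors of the subsequences of
\[(i_1,1),(i_1,2),\dots,(i_k,1),(i_k,2),\]
indexed by their sets of positions, form an admissible pattern. The expected density of $Q$ is at least $(1-k^2/n)\,d(P)$. If $\phi$ is a homomorphism from $D$ to $Q$, then $P$ colors $G_D$: list a set of vertices in increasing order, apply $\phi$ to the first coordinates, and use the color of the resulting sequence. This proves the other inequality.
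\end{proof}

\section{Contractable arrays}\label{sec:arrays}

A \emph{$t$-array} on $V\subseteq\NN$ is a family $Y=(Y_J)_{J\in\binom Vt}$ of random variables with values in a compact metric space $S$. A $t$-array on $\NN$ is \emph{contractable} (or spreadable) if, for each $m$, its restrictions to all $m$-sets have the same law after increasing relabeling. An array is \emph{$j$-local} if $(Y_J)_{J\in\mathcal J}$ and $(Y_J)_{J\in\mathcal J'}$ are independent whenever $|J\cap J'|\le j$ for all $J\in\mathcal J$ and $J'\in\mathcal J'$.

Let $\xi_L$ be independent uniform variables in $[0,1]$, one for each finite $L\subset\NN$, including $L=\emptyset$. For a $t$-set $J$ we write $\xi^J=(\xi_{J_I})_{I\subseteq[t]}$. We split $\xi=(x,y)$, where $x$ consists of the variables with $|L|\le j$ and $y$ of the others, and we split $\xi^J=(x^J,y^J)$ accordingly. The goal of this section is the following theorem.

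\begin{theorem}\label{thm:rep}
Let $j\ge1$. Every contractable $j$-local $t$-array has the law of $(g(y^J))_J$ for some measurable function $g$.
\end{theorem}

We rely on two classical results.

\begin{theorem}[Kallenberg~\cite{Kal92}; {\cite[Theorem 7.15]{Kal}}]\label{thm:kal}
Every contractable $t$-array has the law of $(f(\xi^J))_J$ for some measurable $f:[0,1]^{2^{[t]}}\to S$.
\end{theorem}

Given such a function $f$, take independent uniform variables $\xi_{I,n}$ for $I\subseteq[t]$ and $n\in\NN^I$. The \emph{partite array} of $f$ is the family of the variables $f((\xi_{I,n|_I})_{I\subseteq[t]})$ with $n\in\NN^t$.

\begin{theorem}[Hoover~\cite{Hoo}; see {\cite[Theorem 7.28]{Kal}}]\label{thm:hoover}
If the partite arrays of $f$ and $f'$ have the same law, then there are measurable maps $h_I$, $I\subseteq[t]$, such that
\[f(\xi)=f'\Big(\big(h_I((\xi_L,\xi'_L)_{L\subseteq I})\big)_{I\subseteq[t]}\Big)\quad\text{for almost all }\xi,\xi'\in[0,1]^{2^{[t]}}.\]
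Moreover, for almost every choice of the arguments with $L\ne I$, the map $h_I$ sends Lebesgue measure on the pair $(\xi_I,\xi'_I)$ to Lebesgue measure on $[0,1]$.
\end{theorem}

This theorem is usually stated for jointly exchangeable arrays. To obtain the form above, split each vertex variable into a uniform label in $[t]$ and an independent uniform variable. Let the entry of a tuple record its labels, together with the value of $f$ (or $f'$) when the labels are $1,\dots,t$ in this order. Then restrict the resulting identity to tuples with these labels.

We also need a standard compactness argument.

\begin{lemma}\label{lem:limit}
Suppose that for each $n$ we have an $S$-valued $t$-array on $[n]$. Then some sequence of their restrictions, relabeled increasingly, converges in law to a contractable array on $\NN$. If the given arrays are $j$-local, so is the limit.
\end{lemma}

\begin{proof}
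For each $\ell$, the laws of arrays on $[\ell]$ form a compact metrizable space; fix a metric. Given $m$, Ramsey's theorem provides $n$ and an $m$-set in $[n]$ such that, for each $\ell\le m$, the laws of the restrictions to its $\ell$-subsets are within $1/m$ of each other. Relabel this set as $[m]$, and take a subsequence along which all finite marginals converge. The limit is contractable, and independence is preserved by weak limits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
We use induction on $t$. If $t\le j$, then each entry is independent of itself, so the array is constant. Let $t>j$, and write the array as $Y_J=f(x^J,y^J)$ using Theorem~\ref{thm:kal}.

\medskip\noindent\textbf{Step 1: $Y$ is independent of $x$.}
We use the doubling argument from the theory of quasirandom hypergraphs (cf.~\cite{CHPS}). Fix $m\ge t$, and let $\psi$ be a function of $(Y_J)_{J\subseteq[m]}$ with mean zero and $|\psi|\le1$. Let $L_1,\dots,L_N$ be the $j$-subsets of $[m]$, and let $u_i$ be a function of $(\xi_L)_{L\subseteq L_i}$ with $|u_i|\le1$. The products $u_1\cdots u_N$ span a dense subspace of the square-integrable functions of the $x$-variables inside $[m]$. So it suffices to show that $\EE[\psi u_1\cdots u_N]=0$.

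For $0\le s\le N$ and $\omega\in\{0,1\}^s$, consider the $m$-set
\[e_\omega=\big\{\big(a,(\omega_i)_{i\le s,\ a\notin L_i}\big):a\in[m]\big\}.\]
Embed the union of these sets in $\NN$, sorted by the first coordinate $a$, and let
\[E_s=\EE\prod_{\omega\in\{0,1\}^s}\Big(\psi(e_\omega)\prod_{i>s}u_i(e_\omega)\Big),\]
where $\psi(e)$ and $u_i(e)$ are evaluated on the variables $\xi^e$.

For $s<N$, condition on the variables indexed by sets of vertices whose first coordinates all lie in $L_{s+1}$. The factors $u_{s+1}(e_\omega)$ become constants of absolute value at most $1$. Doubling all other vertices produces two conditionally independent copies of the product of the remaining factors. Thus the Cauchy--Schwarz inequality gives $E_s^2\le E_{s+1}$.

If $\omega_i\ne\omega_i'$, then $e_\omega$ and $e_{\omega'}$ share only vertices with first coordinate in $L_i$, and so at most $j$ vertices. By $j$-locality, $E_N=0$. Hence $E_0=0$, as required. Note that this argument applies to every function $f$ representing $Y$.

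\medskip\noindent\textbf{Step 2: freezing $x$ in the partite array.}
Fix a countable dense set of continuous functions $\chi:S\to\mathbb R$. By the Lebesgue differentiation theorem for vector-valued functions, there is an interior point $x_0$ that is a Lebesgue point of all the $L^1$-valued maps $x\mapsto\chi(f(x,\cdot))$. Let $f_0(y)=f(x_0,y)$, viewed also as a function of $(x,y)$ that ignores $x$. We claim that the partite arrays of $f$ and $f_0$ have the same law.

Any finitely many entries $f(x^{(l)},y^{(l)})$ of the partite array of $f$ can be viewed as entries of $Y$, by placing the $t$ vertex classes in $\NN$ one after another. By Step 1, the expectation of $\prod_l\chi_l(f(x^{(l)},y^{(l)}))$ does not change if we condition each relevant variable $\xi_{I,n}$ with $|I|\le j$ to lie within $\delta$ of the $I$-th coordinate of $x_0$. After this conditioning, each $x^{(l)}$ is uniform on a small cube centered at $x_0$. So as $\delta\to0$, the expectation tends to $\EE\prod_l\chi_l(f_0(y^{(l)}))$. This proves the claim.

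\medskip\noindent\textbf{Step 3: lowering the arity.}
Apply Theorem~\ref{thm:hoover} to $f$ and $f_0$, and encode each pair $(\xi_L,\xi'_L)$ by a single uniform variable. We obtain a new representation of $Y$, of the form
\[Y_J=f_0\big((\theta_{J,I})_{I\subseteq[t],\ |I|>j}\big),\qquad\theta_{J,I}=h_I(\xi^{J_I}),\]
where $\theta_{J,I}$ is uniform conditionally on the variables $\xi_L$ with $L\subsetneq J_I$.

Put $\Theta_J=(\theta_{J,I})_{j<|I|<t}$ and $U_J=\theta_{J,[t]}$. Revealing the variables in order of size shows that $\Theta_J$ is uniform on its cube conditionally on $x$. Likewise, the $U_J$ are independent and uniform conditionally on all $\xi_L$ with $|L|<t$.

For a $(t-1)$-set $K$, let $Z_K$ be the vector of all numbers $h_I(\xi^L)$ with $I\subseteq[t]$, $j<|I|<t$, $L\subseteq K$ and $|L|=|I|$. It is indexed by $I$ and by the position of $L$ in $K$. Then $\Theta_J=\Phi(Z_{\partial J})$, where $Z_{\partial J}=(Z_{J\setminus\{v\}})_{v\in J}$ and $\Phi$ is a fixed coordinate projection.

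Now fix the value of $x$. For almost every choice, the resulting $(t-1)$-array $Z$ has the following properties:
\begin{enumerate}
\item[(a)] $Z$ is $j$-local;
\item[(b)] $\Phi(Z_{\partial J})$ is uniform for every $J$;
\item[(c)] if the $U_J$ are independent uniform variables, independent of $Z$, then the array $\big(f_0(\Phi(Z_{\partial J}),U_J)\big)_J$ has the law of $Y$.
\end{enumerate}
Here (a) holds because $Z_K$ now depends only on the variables $\xi_L$ with $L\subseteq K$ and $|L|>j$, and (c) follows from Step 1.

\medskip\noindent\textbf{Step 4: restoring contractability.}
Fixing $x$ may have destroyed the contractability of $Z$, so we apply Lemma~\ref{lem:limit} to its finite restrictions and obtain a contractable limit $Z^*$. These restrictions satisfy (a)--(c), because $Y$ is contractable. Properties (a) and (b) pass to the limit directly.

Property (c) prescribes the expectations $\EE\prod_l\bar\chi_l(\Phi(Z_{\partial J_l}))$, where the $J_l$ are distinct and $\bar\chi_l(\theta)=\int\chi_l(f_0(\theta,u))\,du$. Approximate each $\bar\chi_l$ in $L^1$ by a continuous function with the same bound. By (b), the resulting error is small uniformly over all the restrictions and the limit. Hence $Z^*$ satisfies (c) as well.

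By induction, we may take $Z^*_K=g'(y^K)$ for some measurable $g'$. Taking $U_J=\xi_J$ in (c) now expresses $Y_J$ as a fixed function of $y^J$.
\end{proof}

\section{Proof of the palette theorem}\label{sec:palette}

\subsection{The lower bound}

Let $P$ color no member of $\cF$. Color the subsets of $[n]$ independently and uniformly at random, and let $H$ consist of the $r$-sets with an admissible pattern. Then $H$ is $\cF$-free. For a fixed $j$-graph $G$, the number $|E(H)\cap K_r(G)|$ has mean $d(P)|K_r(G)|$, and recoloring an $i$-set changes it by at most $n^{r-i}$. Only sizes $j<i<r$ matter. By the bounded differences inequality, the number falls $\eta n^r$ below its mean with probability at most $\exp(-2\eta^2n^{j+1}/r)$. There are at most $2^{n^j}$ choices of $G$, so $H$ is $(d(P),\eta,j)$-dense with high probability. Thus $\pi_j(\cF)\ge d(P)$.

\subsection{The upper bound}

We first pass from dense $\cF$-free hypergraphs to a limit object. We then freeze its variables on sets of size at most $j$, apply Theorem~\ref{thm:rep}, and sample a palette from the result. The limit object is given by the Euclidean correspondence of Elek and Szegedy, together with their lifting of separable realizations.

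\begin{theorem}[\cite{ElSz}]\label{thm:ES}
Let $H_n$ be $r$-graphs with $|V(H_n)|\to\infty$. Let $\mathbf V$ and $\mathbf H$ be the ultraproducts of their vertex sets and edge relations, and give each $\mathbf V^m$ its Loeb probability measure. There are symmetric measurable maps $\phi_i:\mathbf V^i\to[0,1]$ for $i\in[r]$, and a measurable set $W\subseteq[0,1]^{2^{[r]}\setminus\{\emptyset\}}$ invariant under permutations of $[r]$, such that the following holds for every $m$.

For a random $(v_1,\dots,v_m)\in\mathbf V^m$, the variables $\xi_L=\phi_{|L|}((v_i)_{i\in L})$ with $L\subseteq[m]$ and $1\le|L|\le r$ are independent and uniform. Almost surely, for every $r$-set $J\subseteq[m]$, we have $(v_i)_{i\in J}\in\mathbf H$ if and only if $\xi^J\in W$.
\end{theorem}

In this subsection there is no variable $\xi_\emptyset$. If $\pi_j(\cF)=0$, a palette without admissible patterns does what we need. Otherwise, let $0<\ep<d<\pi_j(\cF)$, and apply Theorem~\ref{thm:ES} to $\cF$-free $(d,\eta_n,j)$-dense $r$-graphs with $\eta_n\to0$. The random $r$-graph $\{J\subseteq[m]:\xi^J\in W\}$ is then almost surely $\cF$-free.

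Let $G\subseteq[0,1]^{2^{[j]}\setminus\{\emptyset\}}$ be measurable and invariant under permutations of $[j]$. Let $K(G)$ be the event that $\xi^L\in G$ for all $j$-sets $L\subseteq[r]$. The preimage of $G$ in $\mathbf V^j$ is symmetric and Loeb measurable, so up to a null set it is an ultraproduct of $j$-graphs. The density assumption therefore gives
\begin{equation}\label{eq:dense}
\Pr\big(\xi^{[r]}\in W\text{ and }K(G)\big)\ge d\,\Pr(K(G)).
\end{equation}
Let $w(x^J)$ be the conditional probability that $\xi^J\in W$, given $x$.

\begin{lemma}\label{lem:freeze}
For every $m\ge r$, with positive probability $w(x^J)\ge d-\ep$ for all $r$-sets $J\subseteq[m]$.
\end{lemma}

\begin{proof}
Suppose first that $j\ge2$. Let $B=\prod_{1\le|I|\le j}B_I$ be a box in the domain of $w$ whose sides $B_{\{1\}},\dots,B_{\{r\}}$ are pairwise disjoint. Let $G$ be the union of the projections of $B$ onto the $j$-subsets of $[r]$, each identified with $[j]$ in all possible ways. As $j\ge2$, the event $K(G)$ forces the $r$ vertex variables to lie in different sides $B_{\{i\}}$. So $K(G)$ holds exactly when $x^{[r]}$ lies in one of the $r!$ disjoint permuted copies of $B$. By \eqref{eq:dense} and symmetry, the average of $w$ on $B$ is at least $d$. Hence $w\ge d$ almost everywhere.

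Now let $j=1$, and take an integer $M>r^2/\ep$. If the lemma fails, Ramsey's theorem shows that the set of $x\in[0,1]^M$ with $w(x^J)<d-\ep$ for all $J$ has positive measure. Choose an interior point $x$ of $[0,1]^M$ in this set, with distinct coordinates, such that every $x^J$ is a Lebesgue point of $w$. Let $G$ be the union of the $M$ intervals of length $\delta$ centered at its coordinates. As $\delta\to0$, the average of $w$ on $G^r$ is at most $d-\ep+\binom r2/M+o(1)<d$. This contradicts \eqref{eq:dense}.
\end{proof}

For each $m$, fix a value of $x$ that satisfies Lemma~\ref{lem:freeze} and for which the random $r$-graph on $[m]$ is still almost surely $\cF$-free. Its edge indicators form a $j$-local array in which every entry has mean at least $d-\ep$. By Lemma~\ref{lem:limit} and Theorem~\ref{thm:rep}, there is a measurable function
\[g:[0,1]^{\cR}\times[0,1]\to\{0,1\},\qquad\int g\ge d-\ep,\]
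such that the random $r$-graph $\{J\subset\NN:g(y^J)=1\}$ is almost surely $\cF$-free.

Let $B=\{z\in[0,1]^{\cR}:\int g(z,u)\,du>0\}$, a set of measure at least $d-\ep$. Choose $c_1,\dots,c_s\in(0,1)$ independently and uniformly at random. Let $P$ be the palette with color set $[s]$ in which $(i_I)_{I\in\cR}$ is admissible if $(c_{i_I})_{I\in\cR}$ is a Lebesgue density point of $B$. A pattern with distinct entries is admissible with probability at least $d-\ep$. So for some outcome,
\[d(P)\ge d-\ep-\binom{|\cR|}2\Big/s\ge d-\ep-\frac{4^r}{2s}.\]

Suppose that $P$ colors some $F\in\cF$, with vertex set $[m]$ in its natural order and with coloring $\varphi$. Condition each $\xi_L$ with $L\subseteq[m]$ and $j<|L|<r$ to lie within $\delta$ of $c_{\varphi(L)}$. This event has positive probability. For every edge $e$, the point $(\xi_{e_I})_{I\in\cR}$ is now uniform on a small cube centered at a density point of $B$. So for small $\delta$, with positive probability all these points lie in $B$. The variables $\xi_e$ are independent of them and of each other. Hence with positive probability $g(y^e)=1$ for all edges $e$ of $F$, a contradiction.

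Thus $P$ colors no member of $\cF$. Taking $d-\ep\ge\pi_j(\cF)-4^r/(2s)$ completes the proof of Theorem~\ref{thm:palette}.\qed

\section{Proof of the density theorems}\label{sec:density}

\subsection{Proof of Theorem~\ref{thm:trees}}

The following recursion is similar in spirit to the tree suspensions of~\cite{ADLY}. Let $T_k$ have vertex set $\{0,\dots,2^k\}$ in its natural order, with an edge $\{a,(a+b)/2,b\}$ for each dyadic interval $[a,b]\subseteq[0,2^k]$ of length at least $2$.

In a pattern of a $3$-palette $P$, call the entry in role $\{1,3\}$ the \emph{middle} entry. Let $C_0=C$, and let $C_{i+1}$ be the set of middle entries of admissible patterns whose other two entries lie in $C_i$. By induction, $C_{i+1}\subseteq C_i$, and $C_k$ is the set of colors that the pair $\{0,2^k\}$ can receive in a coloring of $T_k$. So $P$ fails to color $T_k$ exactly when $C_k=\emptyset$.

A pattern with middle entry in $C_i\setminus C_{i+1}$ and other entries in $C_i$ is inadmissible. If $C_k=\emptyset$ and $z_i=|C_i|/|C|$, this gives
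\[1-d(P)\ge\sum_{i=0}^{k-1}(z_i-z_{i+1})z_i^2.\]
Conversely, take any chain $C=C_0\supseteq\dots\supseteq C_k=\emptyset$ and admit all patterns not of the above form. Equality then holds. By induction, the sets defined by this palette are contained in the given ones, so it does not color $T_k$.

Therefore $1-p(\{T_k\})$ is the minimum $\mu_k$ of the sum over $1=z_0\ge\dots\ge z_k=0$. By homogeneity, $\mu_1=1$ and $\mu_k=\min_{z\in[0,1]}(1-z+\mu_{k-1}z^3)$. Inductively $\mu_{k-1}\ge1/3$, so the minimum is attained at $z=(3\mu_{k-1})^{-1/2}$, and $1-\mu_k=2/\sqrt{27\mu_{k-1}}$. Thus $p(\{T_k\})=\lambda_k$.

The degree of $\lambda_k$ is at most $2^{k-1}$. Let $v$ be an extension of the $3$-adic valuation to the algebraic numbers. We have $v(\lambda_2)=-3/2$, and $v(\lambda_k)=-(3+v(\lambda_{k-1}))/2$ whenever $v(\lambda_{k-1})<0$. So $v(\lambda_k)=-1+(-1/2)^{k-1}$ for $k\ge2$. This has denominator $2^{k-1}$, which is therefore also a lower bound for the degree.\qed

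\subsection{Proof of Theorem~\ref{thm:rigid}}

Forbidding all small obstructions and arguing by stability is the approach of Pikhurko~\cite{Pik}, used for palettes in~\cite{KPSS}. With only two colors there is a short argument.

Let $\alpha=\max p_R$, so $0<\alpha<1$. Call an instance on $\{0,\dots,m\}$ \emph{rich} if at least $(\alpha-m^{-1/3})m^k$ of its tuples avoid $0$ and at least $(k\alpha-m^{-1/3})m^{k-1}$ of them contain $0$.

\begin{lemma}\label{lem:rich}
If $m$ is large, then all homomorphisms from a rich instance to $R$ agree at $0$.
\end{lemma}

\begin{proof}
Suppose that for arbitrarily large $m$ some rich instance has homomorphisms $c_0,c_1$ with $c_0(0)=0$ and $c_1(0)=1$. Let $\nu$ be a limit of the distributions of $(c_0(i),c_1(i))$ for uniform $i\in[m]$. Let $a,b\in\{0,1\}^k$ be random vectors whose pairs $(a_l,b_l)$ are independent with law $\nu$.

Counting the tuples that avoid $0$ gives $\Pr(a\in R\text{ and }b\in R)\ge\alpha$. Each of the two events has probability at most $\alpha$. So both have probability exactly $\alpha$, and they coincide almost surely. In particular, neither marginal of $\nu$ is a point mass.

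Suppose that the support of $\nu$ contains both $(u,0)$ and $(u,1)$ for some $u$. Then any two vectors that differ in one entry can both occur as $b$ together with the same $a$. So changing an entry never affects membership in $R$, which is impossible. By symmetry, the support is either $\{(0,0),(1,1)\}$ or $\{(0,1),(1,0)\}$. The latter would make $R$ closed under complements. Hence $a=b$ almost surely.

Counting the tuples that contain $0$ now gives
\[k\alpha\le\sum_{l=1}^k\Pr(\text{$a$ lies in $R$ for both values of its $l$-th entry}).\]
Each term is at most $\Pr(a\in R)=\alpha$. Since $a$ has full support, the term is strictly smaller if membership in $R$ depends on the $l$-th entry, and this is so for some $l$. This is a contradiction.
\end{proof}

Fix a large $m$, and let $\cD_0$ consist of all instances with at most $k(m+1)$ elements that have no homomorphism to $R$. We claim that every relation $Q\subseteq C^k$ of density greater than $\alpha$ receives a homomorphism from a member of $\cD_0$.

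Suppose not. Choose a probability measure $\mu$ on $C$ that maximizes $q=\mu^k(Q)$, so that $q>\alpha$, and restrict $C$ to its support. Fix $v\in C$. By the Lagrange conditions,
\[\sum_{l=1}^k\mu^{k-1}\{u\in C^{k-1}:\text{inserting $v$ into $u$ at position $l$ gives a tuple of }Q\}=kq.\]
Put $u_0=v$, and sample $u_1,\dots,u_m$ independently from $\mu$. Let $D_v$ consist of the tuples $(i_1,\dots,i_k)$ of distinct indices with $(u_{i_1},\dots,u_{i_k})\in Q$. The numbers of its tuples that avoid and contain $0$ have means $qm^k-O(m^{k-1})$ and $kqm^{k-1}-O(m^{k-2})$. Their variances are $O(m^{2k-1})$ and $O(m^{2k-3})$, with all constants depending only on $k$. By Chebyshev's inequality we can fix an outcome in which $D_v$ is rich.

Since $D_v\to Q$, we have $D_v\to R$. By Lemma~\ref{lem:rich}, all homomorphisms to $R$ take the same value $c(v)$ at $0$. Given $(v_1,\dots,v_k)\in Q$, take disjoint copies of $D_{v_1},\dots,D_{v_k}$ and add the tuple formed by their elements $0$. This instance maps to $Q$ and has $k(m+1)$ elements, so it maps to $R$. Hence $(c(v_1),\dots,c(v_k))\in R$. Thus $Q\to R$, which gives $q\le\alpha$. This contradiction proves the claim.

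It remains to make the instances acyclic. For $D\in\cD_0$ on a ground set $X$, let $D'$ be the instance on $X\times[k2^{|X|}]$ with the tuples $((a_1,i_1),\dots,(a_k,i_k))$, where $(a_1,\dots,a_k)\in D$ and $i_1<\dots<i_k$. It is acyclic, and $D'\to D$. If $c$ were a homomorphism from $D'$ to $R$, then the map $c(\cdot,i)$ would be the same for $k$ values of $i$, and this map would be a homomorphism from $D$ to $R$. So $D'\not\to R$.

Let $\cD=\{D':D\in\cD_0\}$. The claim gives $\lambda(\cD)\le\alpha$. The blow-ups of $R$ receive no homomorphism from a member of $\cD$, and their densities approach $\alpha$.\qed

\subsection{Proof of Theorem~\ref{thm:trans}}

We encode a variational problem whose optimum is bounded by a hyperbola. It is a variant of the problem of maximizing the density of the pattern $1010$ in binary words, studied by Kenyon~\cite{Ken}.

Every $w\in(0,1)$ can be written uniquely as $w=c(1+L)$ with $c=e^{-L}\in(0,1)$. The region $\{xy\le c\}$ of the unit square has area $w$, and the integral of $4xy$ over it is $c^2(1+2L)=w^2-c^2L^2$. Put $\psi(w)=c^2L^2/2$, extended by $\psi(0)=\psi(1)=0$. Fix an integer $N$ such that $N\psi\ge2$ on $[1/3,2/3]$ and $(8/9)^N\le\psi(1/2)$. Let
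\[\Lambda=\max_{w\in[0,1]}\big(w(1-w)\big)^N\psi(w).\]

Let $n=2N+2$, and name the positions of a $2n$-tuple $a_1,\dots,a_n,b_1,\dots,b_n$, in this order. The pairs of positions $(a_i,b_i)$ with $i\le N+2$ are \emph{positive}. The pair $(a_2,b_1)$ and the pairs $(a_i,b_i)$ with $i>N+2$ are \emph{negative}. For $Q\subseteq C^{2n}$, let $W^+\subseteq C^2$ be the union of the projections of $Q$ onto the positive pairs, and define $W^-$ in the same way from the negative pairs.

Call $Q$ \emph{tame} if there are no $a,a',b,b'\in C$, not necessarily distinct, with
\[(a,b),(a',b')\in W^+\quad\text{and}\quad(a,b'),(a',b)\in W^-.\]
A violation is witnessed by four tuples. So tameness amounts to receiving no homomorphism from a finite family $\cD$ of instances. Each instance has four tuples and four special elements $a,a',b,b'$, and every other element lies in just one tuple. Each tuple contains one of $a,a'$ and, in a later position, one of $b,b'$. The instances are therefore acyclic: put $a,a'$ before $b,b'$, and insert the other elements in the appropriate gaps. We show that $\lambda(\cD)=\Lambda$.

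Let $Q$ be tame. Then $W^+\cap W^-=\emptyset$. Let $w$ be the density of $W^+$, and let $\gamma$ be the density of the pairs in neither set. For independent uniform $a,a',b,b'\in C$, define
\begin{align*}
\rho&=\Pr\big((a,b),(a',b')\in W^+\text{ and }(a',b)\in W^-\big),\\
\tau&=\Pr\big((a,b),(a',b'),(a,b'),(a',b)\in W^+\big).
\end{align*}
The density of $Q$ is at most $w^N(1-w-\gamma)^N\rho$. Given $(a,b),(a',b')\in W^+$, the three events $(a',b)\in W^-$, $(a,b')\in W^-$ and $(a',b),(a,b')\in W^+$ are disjoint. Hence $2\rho+\tau\le w^2$.

Let $g(a)$ be the proportion of $b$ with $(a,b)\in W^+$, and let $\gamma(a)$ be the proportion with $(a,b)$ in neither set. By tameness, for any $a,a'$ the $W^+$-neighborhood of one of them misses the $W^-$-neighborhood of the other. So their common $W^+$-neighborhood has density at least $\min\{g(a),g(a')\}-\gamma(a)-\gamma(a')$. If $g^*$ is the decreasing rearrangement of $g$ on $[0,1]$, we get
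\[\tau+4\gamma\ge\EE\min\{g(a),g(a')\}^2=\iint_{y<g^*(x)}4xy\,dx\,dy\ge w^2-2\psi(w).\]
The last inequality holds because $\{xy\le c\}$ minimizes the integral among regions of area $w$. It follows that $\rho\le\psi(w)+2\gamma$.

If $w\notin[1/3,2/3]$, the density of $Q$ is at most $(2/9)^N\le4^{-N}\psi(1/2)\le\Lambda$. Otherwise $\psi(w)+2\gamma\le\psi(w)e^{N\gamma}$ and $(1-w-\gamma)^N\le(1-w)^Ne^{-N\gamma}$, so the density is again at most $\Lambda$.

For the lower bound, let $C=\{1/m,2/m,\dots,1\}$. Let $Q$ consist of the tuples in which the product of the two entries is at most $c$ on every positive pair and greater than $c$ on every negative pair. This relation is tame. As $m\to\infty$, its density tends to $(w(1-w))^N\rho$, where $\rho$ is computed for $W^+=\{xy\le c\}$ and its complement $W^-$ in the unit square. For these sets $\gamma=0$ and the neighborhoods are nested, so the estimates above are equalities and $\rho=\psi(w)$. Thus $\lambda(\cD)=\Lambda$.

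Finally, the maximum defining $\Lambda$ is attained at some $w\in(0,1)$. Since $dw/dc=L$ and $d(cL)/dc=L-1$, taking the logarithmic derivative gives
\[\frac{NL(1-2w)}{w(1-w)}+\frac{2(L-1)}{cL}=0.\]
With $c=w/(1+L)$ this becomes $NL^2(1-2w)+2(L^2-1)(1-w)=0$, so
\[w=\omega(L):=\frac{(N+2)L^2-2}{(2N+2)L^2-2}.\]
Here the denominator is non-zero, since otherwise the equation would force $L=0$. Now $e^{-L}=\omega(L)/(1+L)$ with $L>0$, and the Hermite--Lindemann theorem shows that $L$ is transcendental. Furthermore,
\[\Lambda=\big(\omega(L)(1-\omega(L))\big)^N\frac{\omega(L)^2L^2}{2(1+L)^2}.\]
The right-hand side is a rational function of $L$ over $\QQ$. It is not constant, because it vanishes at $0$ but not identically. Therefore $\Lambda$ is transcendental.\qed

\section{Concluding remarks}\label{sec:concl}

Theorem~\ref{thm:palette} contains the zero-density characterization of Li and Liu~\cite{LLz}. Suppose that $F$ has an ordering in which every $(j+1)$-set occupies the same positions in all edges containing it. The same then holds for larger sets, so every palette with an admissible pattern colors $F$, and $\pi_j(F)=0$. If there is no such ordering, then $F$ is not colored by the palette that requires each $(j+1)$-set to be colored by its own role. In that case $\pi_j(F)\ge N^{-N}$, where $N=\binom r{j+1}$.

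The bound on the number of colors in Theorem~\ref{thm:palette} shows that $\pi_j(F)$ can be computed to any given precision by a finite search. In particular, all elements of $\Pi_r$ are computable numbers. It also shows that $\pi_j(\cF)$ is the infimum of $\pi_j(\cF_0)$ over the finite subfamilies $\cF_0\subseteq\cF$, since there are only finitely many palettes with $s$ colors.

We have not determined $\Pi_r$ for any fixed $r$. By Theorem~\ref{thm:mono}, finite families and single hypergraphs give the same set of values when the uniformity may vary, but our proof needs the uniformity to grow with the family. We do not know whether they give the same values in a fixed uniformity, whether some $\Pi_r$ is dense in an interval, or whether $\Pi_3$ contains a transcendental number.

\end{document}
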